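# Nonuniqueness for the semigeostrophic equations with nearly constant density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the three-dimensional periodic semigeostrophic equations are not unique, even when the potential density stays between $1-\varepsilon$ and $1+\varepsilon$. Thus the analogue of Yudovich's theorem is false for this system. In two dimensions we prove nonuniqueness for a density that is bounded below and lies in every $L^p$, $p<\infty$.

## 1. Introduction

Let $d\in\{2,3\}$, and let $Jx=(-x_2,x_1)$ or $Jx=(-x_2,x_1,0)$. The dual semigeostrophic equations on $\mathbb T^d$ are
$$
\partial_t\rho+\operatorname{div}(\rho U)=0,\qquad U=J(x-\nabla\psi),\qquad \det D^2\psi=\rho, \tag{1}
$$
where $\psi(t,\cdot)$ is convex and $\psi-|x|^2/2$ is periodic. As in [17, Definition 1.1], a *weak solution* satisfies the first equation in the sense of distributions and the last in the sense of Aleksandrov. Our solutions will also be weakly continuous in time.

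### Previous results

Global weak solutions were constructed by Benamou–Brenier [4] and Cullen–Gangbo [11]. Positive upper and lower bounds on $\rho$ are propagated. Densities with such bounds form the counterpart of Yudovich's uniqueness class for the planar Euler equations.

In this class, Ambrosio, Colombo, De Philippis and Figalli [2] obtained solutions in physical variables on $\mathbb T^2$. Hölder continuity of $\partial_t\psi$ was proved by Loeper [19] for nearly constant densities, by Le [17] for $d=2$, and by Cui, Gu, Le, Wang and Zhou [10] for $d=3$.

Uniqueness is known only under additional regularity. Loeper [20] proved it for Hölder continuous solutions, and Feldman–Tudorascu [13] proved weak–strong uniqueness under uniform convexity. Uniqueness of weak solutions is recorded as an open problem in [19, §9] and [17, §1.1]. To my knowledge, no counterexample with an integrable density was known.

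### New results

**Theorem A.** *Let $d=3$ and $0<\varepsilon<1$. There are a stationary weak solution $(\bar\rho,\bar\psi)$ of (1), smooth away from the origin, and a global weak solution $(\rho,\psi)$ such that*
$$
\rho(0)=\bar\rho,\qquad \rho(t_k)\neq\bar\rho\quad\text{for a sequence }t_k\to0,
$$
*and $1-\varepsilon\le\rho(t)\le1+\varepsilon$ for all $t\ge0$.*

**Theorem B.** *For $d=2$ the same statement holds with the bounds replaced by the following: $\rho\ge1-\varepsilon$, $\rho\in L^\infty_tL^p_x$ for every $p<\infty$, and $\bar\rho(x)\le C|\log|x||^{2+\varepsilon}$ near the origin.*

**Corollary C.** *Distributional solutions of the periodic three-dimensional semigeostrophic system in physical variables,*
$$
\partial_t\nabla P+\operatorname{div}(\nabla P\otimes u)=J(\nabla P-x),\qquad \operatorname{div}u=0,\qquad P\text{ convex},
$$
*are not determined by $P(0)$.*

Delaying the departure from $\bar\rho$ gives a continuum of solutions with the same datum. The datum is only mildly singular: $|D^2\bar\psi|\le C|\log|x||^{1+\varepsilon}$ near the origin. The solutions in Theorem A are renormalized, by Ambrosio's theorem [1], since $U$ is divergence free and $BV$.

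Uniqueness for *bounded* densities in two dimensions is not settled here. Our construction needs a stationary state with unbounded Hessian, whereas Mooney–Sen [22] show that planar solutions of $\det D^2u=f(u)$, with $f$ between positive constants, are $C^{1,1}$.

### Outline and credit

The stationary state consists of infinitely many nested copies of one unstable vortex. The quadratic
$$\tfrac12(ax_1^2+ax_2^2+a^{-2}x_3^2)$$
has Hessian determinant one, but it speeds up the horizontal dynamics by the factor $a$. In three dimensions each copy can therefore evolve $a$ times faster than the preceding one, with no growth in density. This anisotropic scaling is the one behind X.-J. Wang's examples [24].

Each copy triggers the next larger one, and the delays are summable. We take $a$ close to $1$, so that adjacent vortices are nearly resonant. The signal sent while a vortex is still in its linear regime is then too large to be cancelled by its later nonlinear evolution. All we need to know about that evolution is a sharp far-field bound (Lemma 3).

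The idea of a finite-time inverse cascade of errors goes back to Lorenz [21]. For the planar Euler equations with *unbounded* vorticity, Vishik [23] derived nonuniqueness with a force from an unstable vortex. Unforced examples were recently given by Choi [7], Coiculescu [8] and Hou–Qin–Song–Zhang [16]; those in [8, 16] also start from stationary flows. We do not use these results. Our vortex is a smoothed shielded Rankine vortex, in the spirit of [15, 6], and Lemma 2 combines weak and strong norms as in [3, 18].

## 2. Standard facts

Put $n=d+2$. After a dilation we work on $\mathbb R^d/(4\mathbb Z)^d$, with densities of average one. A function is *even* if it is invariant under $(x_1,x_2)\mapsto-(x_1,x_2)$ and, when $d=3$, under $x_3\mapsto-x_3$. We write $\partial_\theta=Jx\cdot\nabla$ and call $f$ *axisymmetric* if $\partial_\theta f=0$.

We use the following facts; see [5, 9, 14].

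**(F1)** A periodic density $\rho\ge c>0$ determines $\psi$ up to a constant, and $|\nabla\psi-x|\le C$. If $\rho$ is smooth, so is $\psi$. Weak convergence of densities implies uniform convergence of the normalized potentials.

**(F2)** For smooth $u,v$,
$$
\det D^2u-\det D^2v=\operatorname{div}(A\nabla(u-v))=A:D^2(u-v),
$$
where $A=\int_0^1\operatorname{cof}D^2(su+(1-s)v)\,ds$.

**(F3)** For smooth convex $u,v$, the Aleksandrov estimate and the comparison principle give
$$
\sup_{B_r}|u-v|\le\sup_{\partial B_r}|u-v|+Cr\,\|\det D^2u-\det D^2v\|_{L^1(B_r)}^{1/d}.
$$

**(F4)** Suppose $\frac12I\le D^2v\le2I$, $\|D^2v\|_{C^\alpha}\le C$, and $u$ is convex. If
$$\delta=\|u-v\|_\infty+\|\det D^2u-\det D^2v\|_{C^\alpha}$$
is small, then $\|u-v\|_{C^{2,\alpha}}\le C\delta$ on a given compact subdomain. This follows from Caffarelli's interior $C^{2,\alpha}$ estimate and the Schauder estimate for (F2).

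## 3. An unstable vortex

For $a\ge1$ set
$$
S=\operatorname{diag}(1,1,a^{3/2}),\quad b=1\quad(d=3);\qquad S=I,\quad b=a^2\quad(d=2).
$$
Let $\phi,\chi$ be smooth radial functions supported in a ball $B_R$, with $\phi$ constant and $\chi=1$ on $B_3$. For small $\kappa>0$ and $a-1\le\kappa$, define
$$
\Psi=\tfrac12|x|^2+\kappa\phi+\tfrac12\chi\,(a|S^{-1}x|^2-|x|^2),\qquad \rho_*=\det D^2\Psi .
$$
Then $|D^2\Psi-I|\le C\kappa$ and $\int(\rho_*-1)=0$. Moreover $\rho_*=b$ on $B_3$, and $\rho_*=1$ outside $B_R$. Put
$$
\Sigma_0=\{3\le|x|\le R\},\qquad \Sigma=\{2<|x|<R+1\}.
$$

For even $q\in L^2(B_{R+1})$ with integral zero, let $Gq$ be the decaying solution of $\operatorname{div}(\operatorname{cof}(D^2\Psi)\nabla Gq)=q$ in $\mathbb R^d$. Outside $B_{R+1}$ it is even, harmonic and has zero flux. Hence
$$
|Gq|+|x||\nabla Gq|\le C\|q\|_{L^2}|x|^{-d}\qquad(|x|\ge R+2). \tag{2}
$$

In the frame rotating with $e^{tJ}$, equation (1) reads $\partial_t\rho=J\nabla\psi\cdot\nabla\rho$. Write $J\nabla\Psi=\Omega Jx$ and $J\nabla\rho_*=\beta Jx$. The functions $\Omega,\beta$ are smooth and axisymmetric, and $\operatorname{supp}\beta\subset\Sigma_0$. The linearized operator is
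$$
\mathcal Lq=\Omega\,\partial_\theta q-\beta\,\partial_\theta Gq .
$$
It acts on the space $H$ of even functions in $L^2(\Sigma;\mathbb C)$ with integral zero. Let $H_m\subset H$ be the subspace on which $\partial_\theta=im$.

**Lemma 1.** *There is $\phi$ such that, for each sufficiently small $\kappa$, the following hold for all $a$ sufficiently close to $1$, with bounds uniform in $a$.*

*(a) There are $\lambda\in\mathbb C$ with $c\le\gamma:=\operatorname{Re}\lambda\le|\lambda|\le C$, and functions $\Phi\in H_2$, $\zeta\in H_{-2}$, smooth on $\overline\Sigma$, with $\operatorname{supp}\Phi\subset\Sigma_0$. With $z(q)=\int_\Sigma\zeta q$, they satisfy*
$$\mathcal L\Phi=\lambda\Phi,\qquad z(\mathcal Lq)=\lambda z(q),\qquad z(\Phi)=1.$$

*(b) For real $q\in H$, put $q^\perp=q-2\operatorname{Re}(z(q)\Phi)$. Then $\|e^{t\mathcal L}q^\perp\|_{L^2}\le Ce^{\gamma t/8}\|q\|_{L^2}$ for $t\ge0$.*

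*(c) Let $p=(x_1-ix_2)^2$ and $h=G(\beta\partial_\theta\zeta)$. Then $h=c_1p+O(|x|^4)$ at the origin, with $|c_1|\ge c$. The number $c_2=\int p\,\Delta G\Phi$ also satisfies $|c_2|\ge c$.*

*Proof.* **Step 1: the limit $\kappa\to0$.** On each $H_m$, the operator $\mathcal L$ is bounded and depends norm-continuously on $(\kappa,a)$. For $a=1$, the operators $\kappa^{-1}(\mathcal L-\partial_\theta)$ converge on $H_m$, as $\kappa\to0$, to
$$
\mathcal L_0=im\big(\Omega_0+\beta_0(-\Delta)^{-1}\big),\qquad \Omega_0=\phi'/|x|,\quad \beta_0=(\Delta\phi)'/|x|.
$$
This is a compact perturbation of a skew-adjoint operator. Its spectrum off the imaginary axis thus consists of isolated eigenvalues of finite multiplicity, which we find by separating variables.

Regard $\Omega_0$ as a function of $\xi=\log|x|$. Then $\Gamma:=|x|^2\beta_0=\Omega_0''+d\,\Omega_0'$. Let $Y$ be a spherical harmonic of degree $\ell\ge2$ and order $m$. Evenness forces $\ell$ and $m$ to be even. Put
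$$\nu=\ell+\tfrac{d-2}2,\qquad g_\nu(\xi)=\frac{e^{-\nu|\xi|}}{2\nu}.$$
On $q=|x|^{-n/2}f(\xi)Y$, the operator $\mathcal L_0$ acts by $f\mapsto im(\Omega_0f+\Gamma\, g_\nu*f)$. Substituting $f=\Gamma v$, we see that the nonreal eigenvalues of the operator in parentheses, with their algebraic multiplicities, are those of
$$
A_\nu v=\Omega_0v+g_\nu*(\Gamma v)\qquad\text{on }L^2(|\Gamma|\,d\xi).
$$

For small $\tau>0$ define
$$
(e^{d\xi_0},e^{d\xi_1},e^{d\xi_2})=(\tau,1,d+1),\qquad (k_0,k_1,k_2)=(d,\ \tau-d-1,\ 1-\tau).
$$
Let $\Omega_0$ be the mollification at scale $\tau$ of $\frac1d\sum_ik_i(1-e^{d(\xi_i-\xi)})_+$. It has compact support, because $\sum k_i=\sum k_ie^{d\xi_i}=0$. The function $\Gamma$ consists of three bumps, of masses $k_i$, at the points $\xi_i$. On these bumps $\Omega_0$ tends to $0,1,0$ respectively as $\tau\to0$.

Rescale each bump to unit length and let $\tau\to0$. Then $A_\nu$ converges in operator norm. On functions with mean zero on each bump, the limit is multiplication by $0,1,0$. On functions constant on each bump, it is the matrix
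$$
\frac1{2\nu}\begin{pmatrix}d&0&0\\0&2\nu-d-1&-(d+1)^{1-\nu/d}\\0&(d+1)^{-\nu/d}&1\end{pmatrix}.
$$
The lower block has eigenvalues
$$
\frac1{2\nu}\Big(\ell-1\pm\sqrt{(\ell-2)^2-(d+1)^{-2(\ell-1)/d}}\Big).
$$
These are simple and nonreal for $\ell=2$, and real for $\ell\ge3$.

The skew-adjoint part of $A_\nu$ only couples different bumps. Its norm is therefore at most $Ce^{-c\nu}$, uniformly in $\tau$. Since $|m|\le\ell$, this controls all large $\ell$. Consequently, for small fixed $\tau$, the operator $\mathcal L_0$ has an algebraically simple eigenvalue $\lambda_0$ on $H_2$ with $\operatorname{Re}\lambda_0>0$, and its conjugate on $H_{-2}$. All other spectrum, on every $H_m$, has real part at most $\operatorname{Re}\lambda_0/20$. We dilate $x$ so that $\Omega_0$ is supported in $\{3<|x|<R\}$ for some $R$. This defines $\phi$.

**Step 2: perturbation.** Since $G$ maps $H$ boundedly into $W^{2,2}(\Sigma)$, the operator $\beta\partial_\theta G$ has norm at most $C\kappa/|m|$ on $H_m$. Also $\Omega\partial_\theta$ is skew-adjoint. So on $H_m$ we have $\|e^{t\mathcal L}\|\le e^{t\kappa\operatorname{Re}\lambda_0/20}$ whenever $|m|>m_0$, with $m_0$ independent of $\kappa$.

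On the finitely many remaining $H_m$, apply the Riesz–Dunford calculus, first for $\kappa$ small and then for $a$ near $1$. This gives a simple eigenvalue $\lambda$ on $H_2$, with $\gamma/\kappa$ close to $\operatorname{Re}\lambda_0$. It also gives the bound in (b) on the spectral complement of $\lambda,\bar\lambda$.

**Step 3: the eigenfunctions.** With $u=G\Phi$, the eigenvalue equation is $\Phi=\beta u/(\Omega-\lambda/2i)$. The denominator does not vanish, so $\Phi$ is supported in $\Sigma_0$ and is smooth by elliptic regularity.

Let a tilde denote reflection in $x_2$. The transpose of $\mathcal L$ acts on $H_{-2}$ by $\zeta\mapsto2i(\Omega\zeta-G(\beta\zeta))$. Thus $\zeta=\tilde u/(\Omega-\lambda/2i)$, for which $\beta\zeta=\tilde\Phi$, is an eigenfunction of the transpose. Algebraic simplicity gives $\int\zeta\Phi\ne0$, and we normalize $\zeta$ so that this integral is $1$. This proves (a) and (b).

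The function $h$ is a nonzero multiple of $\tilde u$. Its symmetries give $h=c_1p+O(|x|^4)$. For the limit operator $\mathcal L_0$ we have $u=|x|^{1-d/2}v(\xi)Y$, where $v\not\equiv0$ solves a regular linear second-order ODE. Near $\xi=\mp\infty$, $v$ is a multiple of $e^{\pm\nu\xi}$. By ODE uniqueness, neither multiple is zero. Up to nonzero factors these multiples are $c_1$ and $c_2$, so (c) follows by continuity. ∎

We now fix $\phi$, and fix $\kappa$ so small that $|\rho_*-1|\le\varepsilon/4$. **From here on, $C$ and $c$ depend only on these choices. In particular they are independent of $a$.** Fix $\alpha\in(0,1/2)$, independent of $a$, with $3\alpha\le\gamma/8$. Write $\|q\|=\|q\|_{C^\alpha(\mathbb R^d)}$.

**Lemma 2.** *Let $q(t)\in H$ be real, smooth and compactly supported in $\Sigma$. Suppose*
$$\partial_tq=\mathcal Lq+V\cdot\nabla q+f,$$
*where $\operatorname{div}V=0$ and $\|V\|_{C^1(\Sigma)}\le c$. Put $F=\|f\|+\|V\|_{C^1(\Sigma)}\|q\|$ and $z=z(q)$. Then*
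$$
|\dot z-\lambda z-z(f)|\le C\|V\|_{C^1(\Sigma)}\|q\|,
$$
$$
\|q^\perp(t)\|\le Ce^{\gamma t/2}\|q(0)\|+C\int_0^te^{\gamma(t-t')/2}F(t')\,dt'.
$$

*Proof.* The first estimate follows by integration by parts.

Let $\|\cdot\|_*$ be the norm dual to $W^{1,2}(\Sigma)$, and let $\mathcal K=-\beta\partial_\theta G$. The energy estimate gives $\|\mathcal Kv\|_{L^2}\le C\|v\|_*$. The group $e^{t\Omega\partial_\theta}$ has norm at most $C(1+t)$ for $\|\cdot\|_*$. Apply $\perp$ to the identity
$$
e^{t\mathcal L}v=e^{t\Omega\partial_\theta}v+\int_0^te^{(t-t')\mathcal L}\mathcal Ke^{t'\Omega\partial_\theta}v\,dt'
$$
and use Lemma 1(b). This gives $\|e^{t\mathcal L}v^\perp\|_*\le Ce^{\gamma t/8}\|v\|_*$. Since $\|V\cdot\nabla q+f\|_*\le CF$, we obtain
$$
\|q^\perp(t)\|_*\le Ce^{\gamma t/8}\|q(0)\|+C\int_0^te^{\gamma(t-t')/8}F\,dt'. \tag{3}
$$

Next,
$$
\partial_tq^\perp-(J\nabla\Psi+V)\cdot\nabla q^\perp=\mathcal Kq^\perp+f+2\operatorname{Re}\big(zV\cdot\nabla\Phi-(\dot z-\lambda z)\Phi\big).
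$$
The last two terms have $C^\alpha$ norm at most $CF$. Elliptic regularity and interpolation give
$$\|\mathcal Kq^\perp\|\le C\|q^\perp\|_\infty\le\tfrac\gamma8\|q^\perp\|+C\|q^\perp\|_*.$$
After extending $V$ to $\mathbb R^d$, the transporting field has Lipschitz constant at most $3$. Its flow thus increases $C^\alpha$ norms by a factor at most $e^{3\alpha t}\le e^{\gamma t/8}$. Gronwall's inequality and (3) finish the proof. ∎

## 4. The far field of a small inclusion

Define the scale-invariant seminorm
$$
\langle w\rangle_\tau=\tau^{-1}\|(\nabla w)(\tau\,\cdot)\|_{C^{1,\alpha}(\{1/2\le|x|\le1\})}.
$$
In the next lemma $f$ need not be small, and the constants do not depend on its regularity. The exact exponent $n=d+2$ will be essential.

**Lemma 3.** *There are $\delta_0>0$ and $M\ge2$ with the following property. Let $u$ be smooth, even and convex on $\overline B_{\bar r}$, and suppose*
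$$
\det D^2u=1+f,\qquad \operatorname{supp}f\subset B_r,\qquad \int f=0,\qquad r\le\delta_0\bar r,
$$
*and $\delta:=\langle u-|x|^2/2\rangle_{\bar r}\le\delta_0$. Then $u=|x|^2/2+v+w$, where $v,w$ are even, $\det(I+D^2v)=1$ in $B_{\bar r}$, and $w=0$ on $\partial B_{\bar r}$. Moreover*
$$
\|D^2v\|_\infty+\bar r^{\,\alpha}[D^2v]_\alpha\le C\delta,\qquad \|w\|_\infty\le Cr\|f\|_{L^1}^{1/d},
$$
$$
\langle w\rangle_\tau\le C(r/\tau)^n\min\{1,\langle w\rangle_{Mr}\}\qquad(Mr\le\tau\le\bar r).
$$

*Proof.* Scale so that $\bar r=1$. The implicit function theorem gives $v$, with the boundary values of $u-|x|^2/2$ and the stated bound. Since $f\ge-1$ and $\int f=0$, we have $\|f\|_{L^1}\le2|B_r|$. By (F3), $m:=\|w\|_\infty\le Cr$.

Put $r_*=4r+M_0\sqrt m$, with $M_0$ a large constant. This radius is small when $\delta_0$ is small. Rescaling (F4) gives
$$\langle w\rangle_\tau\le Cm/\tau^2\qquad(r_*\le\tau\le3/4).$$
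Also $\langle w\rangle_1\le C\delta$. By (F2), $\operatorname{div}(A\nabla w)=f$, and for $|x|\ge r_*/2$,
$$
|A(x)-A_0|\le\epsilon(|x|),\qquad \epsilon(\tau):=C(\delta\tau^\alpha+m\tau^{-2}),
$$
where $A_0=\operatorname{cof}(I+D^2v(0))$. The function $\epsilon$ is small on $[r_*,2]$. It satisfies $\int_{r_*}^1\epsilon\,d\tau/\tau\le C$, and $\epsilon(t)\le\epsilon(\tau)t/\tau$ for $t\ge\tau$.

**Energy decay.** For this step only, make a linear change of variables, close to the identity, so that $A_0=I$. It preserves the symmetry $x\mapsto-x$. Extend $w$ by zero, and let $\bar w$ denote its spherical mean. For $r_*\le\tau\le1/2$ set
$$
E=\int_{|x|>\tau}A\nabla w\cdot\nabla w,\qquad X=\tau^{-1}\!\int_{\partial B_\tau}(w-\bar w)^2,
$$
$$
T=\tau\int_{\partial B_\tau}|\nabla_{\rm tan}w|^2,\qquad N=\tau\int_{\partial B_\tau}|\partial_rw|^2.
$$
Since $w-\bar w$ contains only harmonics of degree at least two, $T\ge2dX$.

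We claim that
$$dX\le(1+C\epsilon(\tau))E. \tag{4}$$
Let $g(t)=\|(w-\bar w)(t\,\cdot)\|_{L^2(\partial B_1)}$ and $k(t)=(\tau/t)^d$. Then
$$
E\ge\int_\tau^2(1-\epsilon)\Big(g'^2+\frac{2d\,g^2}{t^2}\Big)t^{d-1}dt.
$$
Integration by parts gives
$$
\int_\tau^\infty\Big(g'k'+\frac{2d\,gk}{t^2}\Big)t^{d-1}dt=d\,\tau^{d-2}g(\tau).
$$
The same integral with $g$ replaced by $k$ equals $d\,\tau^{d-2}$. Since $X=\tau^{d-2}g(\tau)^2$, the Cauchy–Schwarz inequality with weight $1-\epsilon$ proves (4).

The flux of $A\nabla w$ through $\partial B_\tau$ is $\int f=0$. Hence
$$
E=-\int_{\partial B_\tau}(w-\bar w)\,A\nabla w\cdot\frac x{|x|}\le\sqrt{XN}+C\epsilon\,(T+N). \tag{5}
$$
Now $2d\sqrt{XN}\le d^2X+N$, and by (4), $d^2X\le T+(d-2)(1+C\epsilon)E$. It follows that $T+N\ge(n-C\epsilon)E$, and so $-\tau E'\ge(n-C\epsilon)E$. Integrating,
$$E(\tau)\le C(\tau_0/\tau)^nE(\tau_0)\qquad(r_*\le\tau_0\le\tau\le1/2).$$
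By (5), $E(\tau_0)\le C\tau_0^d\sup_{\partial B_{\tau_0}}|\nabla w|^2$. Interior and boundary Schauder estimates now give, in the original variables,
$$
\langle w\rangle_\tau\le C(\tau_0/\tau)^n\langle w\rangle_{\tau_0}\qquad(2r_*\le\tau_0\le1/2,\ \ \tau_0\le\tau\le1). \tag{6}
$$

**The size of $r_*$.** Take $\tau_0=2r_*$ in (6) and integrate inward from $\partial B_1$. We find $|w(x)|\le Cm(r_*/|x|)^d$. Thus $|w|\le m/2$ outside a ball of radius $Cr_*$. Applying (F3) on that ball,
$$
m\le Cr_*\|f\|_{L^1}^{1/d}\le C(r+\sqrt m)\,r.
$$
Hence $m\le Cr^2$ and $r_*\le Cr$, and the bound for $\|w\|_\infty$ follows. Choose the constant $M$ so that $Mr\ge2r_*$, and decrease $\delta_0$ so that $Mr\le1/2$. Then $\langle w\rangle_{Mr}\le C$, and (6) with $\tau_0=Mr$ completes the proof. ∎

## 5. Nested vortices

Let $a>1$ be close to $1$, and put $\mu=\frac14(1-1/a)\le\frac1{12}$. Let $\sigma_0,\sigma_1,\dots$ be small positive numbers with
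$$
\sigma_j^2\le\sigma_{j+1}\le\sigma_j,\qquad \sum_ja^{-j}\log(1/\sigma_j)<\infty. \tag{7}
$$
Set $s_j=\sigma_j^n$ and $\ell_j=\sigma_0\cdots\sigma_j$. **The symbol $o(1)$ denotes a quantity tending to zero as $\sigma_0\to0$, uniformly in all indices and in time, when $a$ and the other parameters are fixed.**

Let $\Theta=\Psi-|x|^2/2$, which has compact support. Periodizing the sum, define
$$
\bar\psi^k=\tfrac12|x|^2+\sum_{j=0}^ka^j\ell_j^2\,\Theta(\ell_j^{-1}S^{-j}x),\qquad \bar\rho^k=\det D^2\bar\psi^k .
$$
For a pair $(\rho,\psi)$ at time $t$, define the *level-$j$ variables* on $B_{1/\sigma_j}$ by
$$
\psi_j(x)=a^{-j}\ell_j^{-2}\psi(\ell_jS^je^{tJ}x),\qquad \rho_j(x)=\det D^2\psi_j=b^{-j}\rho(\ell_jS^je^{tJ}x).
$$
Thus $\psi_{j+1}(x)=a^{-1}\sigma_{j+1}^{-2}\psi_j(\sigma_{j+1}Sx)$.

On $B_3$ we have $\Psi=\frac a2|S^{-1}x|^2+\text{const}$. By induction, up to constants, $\bar\psi^k$ equals $\Psi$ in level-$k$ variables and $|x|^2/2$ in level-$(k+1)$ variables. In particular it is convex. By axisymmetry, $(\bar\rho^k,\bar\psi^k)$ is a smooth stationary solution of (1).

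Let $R+1\le r\le(100\sigma_{k+1})^{-1}$. A smooth, even, positive density $\rho$ has **type $(k,r)$** if $\rho-\bar\rho^k$ is a sum of $k+2$ functions, each with integral zero:

* for each $0\le j\le k$, one supported in the level-$j$ copy of $\Sigma$;
* one, called the *core*, supported in the level-$(k+1)$ copy of $B_r$.

For such $\rho$ and $0\le j\le k$, let $q_j=\rho_j-\rho_*$ on $\Sigma$, extended by zero. Put $r_j=R+1$ for $j\le k$, and $r_{k+1}=r$. Then for $0\le j\le k+1$, the function $\rho_j-1$ is supported in $B_{r_j}$ and has integral zero.

Let $R_1=M(R+1)$, $\mathcal A=\{1/2\le|x|\le R_1\}$ and $|u|_{\mathcal A}=\|\nabla u\|_{C^{1,\alpha}(\mathcal A)}$. Define
$$
\omega_j=|\psi_j-\Psi|_{\mathcal A},\qquad \omega_{-1}=\langle\psi-|x|^2/2\rangle_1,\qquad \mathcal R_j=\psi_j-\Psi-Gq_j .
$$
Finally, define the weights
$$W_j=W_j^k=(s_{j+1}\cdots s_k)^{1-\mu}\quad(-1\le j<k),\qquad W_k=1.$$

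**Proposition 4.** *There is $y_0>0$, independent of $a$, such that the following holds for sufficiently small $\sigma_0$. Suppose $\rho$ has type $(k,r)$ and*
$$
I_k:=s_{k+1}r^n\le y\le y_0,\qquad \|q_j\|\le W_jy\quad(0\le j\le k).
$$
*Then:*

*(i) $\omega_j\le CW_jy$ for $-1\le j\le k$.*

*(ii) $|\mathcal R_j|_{\mathcal A}\le o(1)W_jy$ for $0\le j<k$, and $|\mathcal R_k|_{\mathcal A}\le C(I_k+s_k^{1/2}y+y^2)$.*

*(iii) If $k\ge1$, then with $c_*=c_1c_2\,b\det S$,*
$$
z(-\beta\partial_\theta\mathcal R_{k-1})=s_k\Big(c_*z(q_k)+O(\|q_k^\perp\|+I_k+y^2)+o(1)y\Big).
$$

*(iv) On $B_{2r}$, $\ |\nabla\psi_{k+1}-x|\le Cr\big(y+r^{-1}\|\rho_{k+1}-1\|_{L^1}^{1/d}\big)^{1/2}$.*

*Proof.* Let $\delta$ be a small constant. For $-1\le j<k$ put
$$I_j=s_{j+1}\min\{1,\omega_j+\omega_{j+1}\}.$$

**Step 1: the gaps.** Suppose $0\le j\le k+1$ and $\omega_{j-1}\le\delta$. Then $\langle\psi_j-|x|^2/2\rangle_{1/\sigma_j}\le C\omega_{j-1}$. Lemma 3 gives
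$$\psi_j=|x|^2/2+v_j+w_j\quad\text{on }B_{1/\sigma_j},\qquad |D^2v_j|\le C\omega_{j-1}.$$
For $Mr_j\le\tau\le1/\sigma_j$ it also gives
$$
\langle w_j\rangle_\tau\le C\tau^{-n}\min\{1,\omega_{j-1}+\omega_j\}\quad(j\le k),\qquad \langle w_{k+1}\rangle_\tau\le C\tau^{-n}r^n. \tag{8}
$$

**Step 2: smallness.** Since $\|\rho-1\|_{L^1}\le C\sigma_0^d$, (F1) and (F4) show that $\psi-|x|^2/2$ is $o(1)$ in $C^{2,\alpha}$, modulo constants, on the torus minus $B_{1/4}$. In particular $\omega_{-1}=o(1)$.

Suppose next that $0\le j\le k$ and $\omega_{j-1}=o(1)$. By (8), $|w_j|\le C|x|^{-d}$ for $|x|\ge R_1$. For fixed $\tau\ge2R_1$, (F3) gives
$$
\sup_{B_\tau}|\psi_j-\Psi-v_j(0)|\le C\omega_{j-1}\tau^2+C\tau^{-d}+C\tau\big(\|q_j\|^{1/d}+\sigma_{j+1}r_{j+1}\big).
$$
Choose $\tau$ large, then $y_0$ small, then $\sigma_0$ small. By (F4), $\omega_j\le\delta$.

**Step 3: linearization.** Suppose $0\le j\le k$ and $\omega_{j-1},\omega_j\le\delta$. Let $\chi_0$ be a radial cutoff, equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$. We remove the deeper levels by setting
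$$
\tilde\psi=\psi_j-\chi_0\hat w,\qquad \hat w(x)=a\sigma_{j+1}^2\,w_{j+1}(\sigma_{j+1}^{-1}S^{-1}x).
$$
By (8) and the boundary condition for $w_{j+1}$, the function $\hat w$ is $O(I_j)$ in $C^{2,\alpha}(\{1/4\le|x|\le1/2\})$. Hence
$$\det D^2\tilde\psi=\rho_*+q_j+g_j,$$
where $g_j$ is supported in that annulus and $\|g_j\|\le CI_j$. By (F2), $\int g_j=0$.

The function $u=\tilde\psi-\Psi-v_j$ vanishes on $\partial B_{1/\sigma_j}$. By (F2) it solves
$$
\operatorname{div}(A\nabla u)=q_j+g_j+g',\qquad g'=\rho_*-\det D^2(\Psi+v_j).
$$
Since $\det(I+D^2v_j)=1$, the function $g'$ is supported in $\overline B_R$ and has integral zero. Also $\|g'\|\le C\omega_{j-1}$. By Step 1,
$$A-\operatorname{cof}D^2\Psi=O(\omega_{j-1}+\omega_j+I_j)$$
in $L^\infty(B_{1/\sigma_j})$ and in $C^\alpha(B_{2R_1})$.

Compare $u$ with $\chi_0(\sigma_jx)\,G(q_j+g_j)$. By (2), the cutoff changes the gradient of the latter function by at most $Cs_j^{1/2}(\|q_j\|+I_j)$ in $L^2$. The energy estimate on $B_{1/\sigma_j}$, followed by the Schauder estimate on $B_{2R_1}$, gives
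$$
|\mathcal R_j-Gg_j|_{\mathcal A}\le C\omega_{j-1}+C(\omega_j+I_j+s_j^{1/2})(\|q_j\|+I_j). \tag{9}
$$
In particular, for a constant $C_1$,
$$
\omega_j\le C_1(\|q_j\|+\omega_{j-1}+I_j). \tag{10}
$$
Removing $w_0$ in the same way on the torus, and using the periodic Schauder estimate, gives $\omega_{-1}\le C_1I_{-1}$.

**Step 4: proof of (i), (ii) and (iv).** We show by upward induction that
$$
\omega_j\le\delta,\qquad \omega_j\le2C_1(W_jy+I_j). \tag{11}
$$
This holds for $j=-1$. If it holds for $j-1$, then $\omega_{j-1}=o(1)$, and Step 2 gives $\omega_j\le\delta$. Moreover
$$\omega_{j-1}\le2C_1\big(s_j^{1-\mu}W_jy+s_j(\omega_{j-1}+\omega_j)\big),$$
so $\omega_{j-1}\le o(1)(W_jy+\omega_j)$. Inserting this in (10) proves (11).

Now $\omega_k\le4C_1y$. Since $s_{j+1}W_{j+1}=s_{j+1}^\mu W_j$, downward induction in (11) gives $\omega_j\le4C_1W_jy$. This is (i). It implies $I_j\le Cs_{j+1}^\mu W_jy$ for $j<k$, and then (9) gives (ii).

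On $B_{4r}$, Lemma 3 shows that $\psi_{k+1}$ differs from $|x|^2/2+\text{const}$ by at most
$$m=C\big(yr^2+r\|\rho_{k+1}-1\|_{L^1}^{1/d}\big)\le Cr^2.$$
Convexity gives $|\nabla\psi_{k+1}-x|\le C\sqrt m$ on $B_{2r}$, which is (iv).

**Step 5: proof of (iii).** Use (9) with $j=k-1$. Since $s_{k-1}\le s_k^{1/2}$, its right side is at most $Cs_k^{5/4-\mu}y=o(1)s_ky$. It remains to compute
$$z(-\beta\partial_\theta Gg_{k-1})=\int h\,g_{k-1}.$$

Write $\sigma=\sigma_k$, $v=v_k$, $w=w_k$, and put
$$\tilde w=(1-\chi_0(\sigma Sx))\,w,\qquad \tilde h=\sigma^{-2}h(\sigma Sx).$$
The function $\tilde h$ is harmonic in $B_{1/\sigma}$, and $\tilde h=c_1p+O(\sigma^2|x|^4)$. A change of variables gives
$$
\int h\,g_{k-1}=s_k\,b\det S\int_{R_1<|x|<1/\sigma}\tilde h\,\big[\det(I+D^2v+D^2\tilde w)-1\big]. \tag{12}
$$
In this region $|D^2w|+|D^2\tilde w|\le Cy|x|^{-n}$ and $\det(I+D^2v+D^2w)=1$. The bracket therefore equals
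$$
\Delta(\tilde w-w)+O\big(y|x|^{-n}(\omega_{k-1}+y|x|^{-n})\big).
$$
Since $|\tilde h|\le C|x|^2$, the error contributes at most
$$C\big(y\,\omega_{k-1}\log(1/\sigma)+y^2\big)\le o(1)y+Cy^2$$
to the integral on the right of (12). By Green's formula, the main term contributes
$$\int_{\partial B_{R_1}}(\tilde h\,\partial_rw-w\,\partial_r\tilde h).$$
Near this sphere $w=Gq_k+\mathcal R_k-v$, and additive constants contribute nothing. So the main term is
$$
c_1\int p\,\Delta Gq_k+O\big(|\mathcal R_k|_{\mathcal A}+\omega_{k-1}+\sigma^2y\big).
$$
Finally, $\int p\,\Delta G\overline\Phi=0$ by angular symmetry. Hence $\int p\,\Delta Gq_k=c_2z(q_k)+O(\|q_k^\perp\|)$. Together with (i) and (ii), this proves (iii). ∎

## 6. The cascade

Fix $N\ge1$, and let $K$ be a smooth radial mollifier of radius at most $\ell_{N+1}s_{N+1}$. We use the regularized system
$$
\partial_t\rho+J(x-\nabla K*\psi)\cdot\nabla\rho=0,\qquad \det D^2\psi=\rho. \tag{13}
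$$
For smooth, even, positive data it has a global even solution, smooth in $x$ and $C^1$ in $t$. To see this, on each unit time interval map a continuous path of even densities, with the bounds of the datum, to the solution of the linear transport equation with the velocity that path generates. By (F1) this map is continuous. It is compact because the velocities are bounded in every $C^m$. Schauder's fixed point theorem applies.

In level-$j$ variables, for $j\le N+1$, equation (13) becomes
$$a^{-j}\partial_t\rho_j=J\nabla(K_j*\psi_j)\cdot\nabla\rho_j.$$
Here $K_j$ is an axisymmetric mollifier of radius at most $s_{N+1}$, so $K_j*\Psi$ is axisymmetric. While $\rho$ has type $(k,r)$, we therefore have, for $j\le k$,
$$
a^{-j}\partial_tq_j=\mathcal Lq_j+V_j\cdot\nabla q_j+f_j,
$$
where $V_j=J\nabla(K_j*\psi_j-\Psi)$ and $f_j=-\beta\partial_\theta\big(K_j*(\psi_j-\Psi)-Gq_j\big)$. These satisfy
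$$
\|V_j\|_{C^1(\Sigma)}\le C(\omega_j+s_{N+1}),\qquad \|f_j+\beta\partial_\theta\mathcal R_j\|\le Cs_{N+1}\omega_j. \tag{14}
$$
Write $z_j=z(q_j)$. Given $\Lambda\ge1$, we say that **$(H_k)$ holds** at a given time if:

* $\rho$ has type $(k,R+1)$;
* for $0\le j\le k$, $\|q_j\|\le W_j^{k+1}$, and $\operatorname{supp}q_j$ lies within distance $(W_j^{k+1})^{1/2}$ of $\Sigma_0$;
* $|z_k|\ge\Lambda s_{k+1}$.

**Proposition 5.** *There are $\Lambda\ge1$, $\eta\in(0,1)$ and $a>1$ such that the following holds for all sufficiently small $\sigma_0$, uniformly in $N$. Suppose $0\le k\le N$ and a solution of (13) satisfies $(H_k)$ at some time. Then, after a further time at most $\gamma^{-1}a^{-k}\log(1/s_{k+1})$, it satisfies $|z_k|\ge\eta/2$. If $k\ge1$, it satisfies $(H_{k-1})$ at that same time.*

*Proof.* The parameters are chosen in this order: large constants $\hat r$ and $C_0$; then $\Lambda$ large and $\eta$ small; then $a$ close to $1$; finally $\sigma_0$ small.

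Shift the initial time to $0$ and multiply time by $a^k$, so that level $j$ evolves at rate $a^{j-k}$. Put $s=s_{k+1}$ and $Z=|z_k(0)|$. Then $\Lambda s\le Z\le Cs^{1-\mu}$. Define $T$ by
$$Ze^{\gamma T}=\eta.$$
We have $e^{\gamma T}\le1/s$, and $T\to\infty$ as $\sigma_0\to0$.

Let $\gamma'=(1-3\mu)\gamma$. Thus $\gamma'\ge3\gamma/4$ and $\gamma'>\gamma/a=(1-4\mu)\gamma$. Set
$$
y(t)=C_0\big(s^{1-\mu}e^{\gamma't}+Ze^{\gamma t}\big),\qquad r(t)=\hat r\,e^{\gamma t/(2n)}.
$$
On $[0,T]$ we have
$$
y\le C_0(s^{2\mu}+\eta)\le2C_0\eta\le\min\{y_0,1\},\qquad I_k=\hat r^{\,n}se^{\gamma t/2}=o(1)\,y.
$$
We claim that on $[0,T]$,
$$
\rho\text{ has type }(k,r(t)),\qquad \|q_j(t)\|\le W_jy(t)\quad(0\le j\le k). \tag{15}
$$
This holds initially. The conditions on the integrals persist as long as the support conditions do, because the velocity is divergence free and $\rho$ is constant in each gap. By continuity, it suffices to assume (15) up to some time and improve the bounds on the supports and norms. Proposition 4 is available up to that time.

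**Step 1: supports.** Each $q_j$ is transported by a field with radial component $O(\omega_j)$, with a source supported in $\Sigma_0$. So its support stays within distance
$$
(W_js^{1-\mu})^{1/2}+CW_j\int_0^Ty\,dt\le\big(o(1)+CC_0\eta\big)W_j^{1/2}\le\tfrac12W_j^{1/2} \tag{16}
$$
of $\Sigma_0$.

The norm $\|\rho_{k+1}-1\|_{L^1}$ is conserved, and initially it is at most $2|B_{R+1}|$. By Proposition 4(iv), the radial speed in the core is at most $Cr(y+1/\hat r)^{1/2}$. This is less than $\dot r=\gamma r/(2n)$ if $\hat r>R+1$ is a large constant and $C_0\eta$ is small. The core thus stays strictly inside $B_{r(t)}$. From now on we absorb $\hat r$ into $C$.

**Step 2: level $k$.** Let $F_j=\|f_j\|+\|V_j\|_{C^1(\Sigma)}\|q_j\|$. Proposition 4 and (14) give
$$
F_k\le C\big(se^{\gamma t/2}+s_k^{1/2}y+y^2\big)\le\big(CC_0\eta+o(1)\big)y.
$$
On $[0,T]$ we have
$$
s_k^{1/2}e^{-\gamma t}y\le CC_0s^{5/4-\mu},\qquad e^{-\gamma t}y^2\le2C_0^2\big(s^{1+4\mu}+Z^2e^{\gamma t}\big).
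$$
Since $T\le C\log(1/s)$, the integral of $e^{-\gamma t}F_k$ is at most $Cs+CC_0^2\eta Z$. Lemma 2 now yields
$$
|z_k(t)-z_k(0)e^{\lambda t}|\le\vartheta Ze^{\gamma t},\qquad \vartheta:=C(\Lambda^{-1}+C_0^2\eta), \tag{17}
$$
$$
\|q_k^\perp(t)\|\le Cs^{1-\mu}e^{\gamma t/2}+\big(CC_0\eta+o(1)\big)y. \tag{18}
$$
By the choice of $\Lambda$ and $\eta$, we can make $\vartheta$ as small as we wish, independently of $a$. We take $\vartheta\le1/2$. Then
$$\|q_k\|\le\big(C/C_0+CC_0\eta+o(1)\big)y\le y/2.$$

**Step 3: levels $j<k$.** Here $F_j\le o(1)W_jy$, and the rate $a^{j-k}$ is at most $1/a$. Lemma 2 gives
$$
\|q_j(t)\|\le Ce^{\gamma t/a}\|q_j(0)\|+C\int_0^te^{\gamma(t-t')/a}F_j\,dt'\le\Big(\frac C{C_0}+\frac{o(1)}\mu\Big)W_jy\le\frac12W_jy.
$$

This proves (15). By (17), $|z_k(T)|\ge\eta/2$. For $k\ge1$, (15) and (16) give the first two conditions of $(H_{k-1})$ at time $T$, with level $k$ now counted as part of the core. It remains to verify the third.

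**Step 4: the next vortex is triggered.** We have
$$\|V_{k-1}\|_{C^1(\Sigma)}\|q_{k-1}\|+s_{N+1}\omega_{k-1}=o(1)s_ky.$$
Lemma 2, Proposition 4(iii), (14), (17) and (18) therefore give
$$
a\dot z_{k-1}=\lambda z_{k-1}+s_k\big(c_*z_k(0)e^{\lambda t}+\mathcal E(t)\big),
$$
where
$$
|\mathcal E(t)|\le(C\vartheta+o(1))Ze^{\gamma t}+CC_0s^{1-\mu}e^{\gamma't}.
$$
We solve this ODE and estimate the three contributions to $z_{k-1}(T)$.

The initial value contributes at most
$$
C(s_ks)^{1-\mu}e^{\gamma T/a}\le Cs_k^{1-\mu}s^{3\mu}\le Cs_k^{1+2\mu}.
$$
The error $\mathcal E$ contributes at most
$$
\frac{s_k}\mu\big((C\vartheta+o(1))\eta+CC_0s^{2\mu}\big).
$$
The main term contributes
$$
s_k\,c_*z_k(0)\,\frac{e^{\lambda T}-e^{\lambda T/a}}{4\mu a\lambda}.
$$
Since $e^{-4\mu\gamma T}=o(1)$, this has modulus at least $cs_k\eta/\mu$. Altogether,
$$
|z_{k-1}(T)|\ge s_k\Big((c-C\vartheta)\frac\eta\mu-o(1)\Big).
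$$
Choose $\Lambda$ and $\eta$ so that also $C\vartheta\le c/2$. None of $c,\Lambda,\eta$ depends on $a$. We may therefore choose $a$ so close to $1$ that $c\eta/(2\mu)\ge\Lambda+1$. For small $\sigma_0$ we conclude that $|z_{k-1}(T)|\ge\Lambda s_k$. ∎

## 7. Proofs of the main results

### Theorems A and B

Fix the parameters of Proposition 5, and set
$$\log(1/\sigma_j)=a^{2j/(2+\varepsilon)}\log(1/\sigma_0).$$
This sequence satisfies (7). Let $\bar\psi=\lim\bar\psi^k$ and $\bar\rho=\lim\bar\rho^k$. Away from the origin these sequences are locally eventually constant, so the limits are smooth there.

Consider the level-$j$ copy of $B_R$ with the level-$(j+1)$ copy removed. On this set
$$
|b^{-j}\bar\rho-1|\le\varepsilon/4,\qquad |D^2\bar\psi|\le Ca^j,\qquad |\log|x||\ge c\,a^{2j/(2+\varepsilon)}.
$$
Since $b=1$ for $d=3$ and $b=a^2$ for $d=2$, this gives the stated bounds on $\bar\rho$ and $D^2\bar\psi$.

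Let $\rho^N$ solve (13) with initial datum $\bar\rho^N$, perturbed only at level $N$ by
$$q_N=2\Lambda s_{N+1}\operatorname{Re}\Phi.$$
This datum satisfies $(H_N)$, since $z_N=\Lambda s_{N+1}$ and $\|q_N\|\le C\Lambda s_{N+1}\le s_{N+1}^{1-\mu}$. The data are at least $1-\varepsilon$, and at most $1+\varepsilon$ when $d=3$. They are bounded by $2\bar\rho$, so they converge to $\bar\rho$ in every $L^p$, $p<\infty$. The flow of (13) preserves the constant bounds and all $L^p$ norms.

Apply Proposition 5 for $k=N,N-1,\dots,0$. We obtain times
$$
t_k^N\le T_k:=\gamma^{-1}\sum_{j\ge k}a^{-j}\log(1/s_{j+1})
$$
at which $|z_k|\ge\eta/2$. By (7), $T_k\to0$. Since $\int_\Sigma\zeta\rho_*=0$, we have, in level-$k$ variables,
$$
\Big|\int_\Sigma\zeta\,\rho_k^N(t_k^N)\Big|\ge\eta/2. \tag{19}
$$

The velocities are uniformly bounded, so $\partial_t\rho^N$ is bounded in $W^{-1,2}$. Along a subsequence, $\rho^N(t)\rightharpoonup\rho(t)$ in $L^2$, locally uniformly in $t$. The limit is weakly continuous, obeys the stated bounds, and has $\rho(0)=\bar\rho$.

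By (F1), for each $t$ the normalized convex functions $K*\psi^N(t)$ converge uniformly to the potential $\psi(t)$ of $\rho(t)$. Their gradients converge almost everywhere. The velocities therefore converge strongly in $L^2_{\rm loc}$, and $(\rho,\psi)$ is a global weak solution of (1). The same argument, applied to the stationary solutions $\bar\rho^N$, shows that $\bar\rho$ is a stationary weak solution.

For each $k$, let $t_k\le T_k$ be a limit point of $t_k^N$. Then (19) gives
$$\Big|\int_\Sigma\zeta\,\rho_k(t_k)\Big|\ge\eta/2.$$
The corresponding integral for $\bar\rho$ is zero. Hence $\rho(t_k)\ne\bar\rho$, and $t_k\to0$. ∎

### Corollary C

We follow [2]. Let $d=3$. For the smooth approximations above, with velocity $U$, differentiating the Monge–Ampère equation in time gives
$$\operatorname{div}\big(\rho(D^2\psi)^{-1}\nabla\partial_t\psi\big)=-\operatorname{div}(\rho U).$$
Testing with $\partial_t\psi$, as in [19], we obtain
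$$
\int\rho\,(D^2\psi)^{-1}\nabla\partial_t\psi\cdot\nabla\partial_t\psi\le\int\rho\,D^2\psi\,U\cdot U\le C.
$$
By [12], the two-sided bounds on $\rho$ give a uniform bound for $D^2\psi$ in $L^{1+\delta}$, for some $\delta>0$. Hölder's inequality then bounds $\nabla\partial_t\psi$ in $L^{1+\delta'}$, for some $\delta'>0$. These bounds pass to the limit.

Thus, for both solutions in Theorem A, $\nabla\psi$ is locally $W^{1,1}$ in $(t,x)$. By Caffarelli's regularity theory [14] it is continuous, and at each time it is a homeomorphism carrying $\rho\,dx$ to Lebesgue measure.

Let $P$ be the Legendre transform of $\psi$, and define $u\in L^1_{\rm loc}$ by
$$u(t,\nabla\psi)=(\partial_t+U\cdot\nabla)\nabla\psi.$$
Let $\varphi\in C_c^\infty([0,\infty)\times\mathbb R^3)$. Since $\rho$ and $\rho U$ are bounded, we may test (1) with $\varphi(t,\nabla\psi)$ and with $x\,\varphi(t,\nabla\psi)$. After changing variables by $\nabla\psi$, the first choice gives $\operatorname{div}u=0$. The second gives
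$$
\iint\Big[\nabla P\,(\partial_t\varphi+u\cdot\nabla\varphi)+J(\nabla P-x)\varphi\Big]+\int\nabla P(0)\,\varphi(0)=0.
$$
This is the weak form of the system in Corollary C. The two solutions have the same $P(0)$. Their fields $\nabla P(t_k)$ differ, because $\nabla P(t)$ carries Lebesgue measure to $\rho(t)\,dx$. ∎
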